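\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\ind}{\mathbf 1}

\title[Balanced walks with local self-interaction]{Transience and Brownian scaling of balanced walks with local self-interaction in dimensions at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

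\begin{document}
\begin{abstract}
We consider walks on $\ZZ^d$ whose step law is centered and depends, in an arbitrary translation-invariant way, on the earlier visits to a bounded neighborhood of the current position. Under an ellipticity assumption, we prove that for $d\ge3$ every such walk is transient, obeys a strong law for its range, and scales to a Brownian motion with deterministic covariance. The interaction need not be weak. This gives transience and a quenched invariance principle in all uniformly elliptic i.i.d.\ balanced cookie environments. We also show that the range of an elliptic lattice martingale has at least the order of the range of simple random walk, which settles a question of Menshikov and Popov.
\end{abstract}
\maketitle

\section{Introduction}

A walk with centered steps can be recurrent in any dimension. Peres, Popov and Sousi \cite[Theorem 1.5]{PPS} constructed, for each $d\ge3$, a recurrent nearest-neighbor martingale on $\ZZ^d$ with transition probabilities bounded below. Their walk favors its largest coordinate, so it must know where the origin is. An excited random walk, in the sense of Benjamini and Wilson \cite{BW}, consults only the history of the site it occupies. It is natural to ask whether local information of this kind can ever make a centered walk recurrent when $d\ge3$.

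Benjamini, Kozma and Schapira \cite{BKS} began the study of this question with walks that use one set of coordinates on first departures and another on later departures. Transience of these walks for $d\ge3$ was proved case by case in \cite{BKS,PSS,CPR,PQ}, and Qin \cite{Qin} recently settled the last cases. The proofs rely on the particular step laws. The trace condition of \cite{PPS} covers any two nondegenerate laws, but the recurrent example shows that in $\ZZ^3$ it cannot cover all triples.

More is known when a stationary measure for the environment seen from the walker is available. For static balanced environments, see Lawler \cite{Lawler}, Guo and Zeitouni \cite{GZ}, and Berger and Deuschel \cite{BD}. Chan, Greco, Levine and Li \cite{CGLL} proved an invariance principle for martingale walks with Markovian memory at each site, started from such a stationary environment.

We answer the question for all elliptic local rules at once, and we also identify the scaling limit.

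\subsection{The model and main results}
Fix integers $K\ge1$ and $\rho\ge0$. Let $S$ be a process in $\ZZ^d$ adapted to $(\FF_n)$, with steps $\xi_n=S_{n+1}-S_n$. We call $S$ a \emph{$K$-elliptic martingale} if, for every $n$ and every unit vector $\theta$,
\begin{equation}\label{eq-ell}
 |\xi_n|\le K,\qquad \EE[\xi_n\mid\FF_n]=0,\qquad
 \EE\bigl[(\theta\cdot(S_{n+K}-S_n))^2\mid\FF_n\bigr]\ge1/K .
\end{equation}
The \emph{view} at time $n$ is
\[
 \Lambda_n=\bigl\{(n-k,\,S_k-S_n,\,\xi_k):\ k<n,\ |S_k-S_n|\le\rho\bigr\}.
\]
It records the age, the relative position and the outgoing step of every earlier visit within distance $\rho$. A \emph{local balanced walk} is a $K$-elliptic martingale in its natural filtration, with $S_0=0$, such that
\begin{equation}\label{eq-rule}
 \PP(\xi_n=e\mid\FF_n)=p(\Lambda_n,e)
\end{equation}
for a fixed function $p$ with values in $[0,1]$. If $\rho>0$, we also require a fixed step $e_*\ne0$ with
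\begin{equation}\label{eq-straight}
 \PP(\xi_n=e_*\mid\FF_n)\ge1/K\qquad\text{for all }n.
\end{equation}
If $\rho=0$, we do not assume \eqref{eq-straight}, and $e_*$ denotes the first coordinate vector.

Every nearest-neighbor rule with $p(\Lambda,e)=p(\Lambda,-e)\ge\kappa>0$ defines such a walk. The rule may use the numbers of visits to nearby sites and edges, their order and their ages. No monotonicity or continuity is assumed.

\begin{theorem}\label{thm-trans}
Every local balanced walk in dimension $d\ge3$ is transient. More precisely, for each $\varepsilon>0$ there is $C<\infty$ such that
\begin{equation}\label{eq-tail}
 \sum_{k\ge n}\PP(S_k=v)\le Cn^{1-d/2+\varepsilon},\qquad v\in\ZZ^d,\ n\ge1,
\end{equation}
and $\log(1+|S_n|)/\log n\to1/2$ almost surely.
\end{theorem}

Simple random walk shows that the exponent $1-d/2$ cannot be improved. Write $R_n=|\{S_0,\ldots,S_{n-1}\}|$ for the size of the range.

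\begin{theorem}\label{thm-lln}
Let $S$ be a local balanced walk in dimension $d\ge3$. For every bounded function $f$ there is a constant $q(f)$ such that
\begin{equation}\label{eq-lln}
 \frac1n\sum_{k<n}f(\Lambda_k,\xi_k)\longrightarrow q(f)\qquad\text{almost surely}.
\end{equation}
Moreover, $R_n/n$ converges almost surely to a positive constant, and $(S_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}$ converges in law to a Brownian motion with a deterministic positive definite covariance $\Sigma$.
\end{theorem}

A \emph{cookie environment} assigns to each site $x$ a sequence of laws $(\omega_{x,k})_{k\ge1}$, and the $k$-th departure from $x$ uses $\omega_{x,k}$.

\begin{corollary}\label{cor-cookie}
Let $d\ge3$. Suppose that the sequences $(\omega_{x,k})_{k\ge1}$ are i.i.d.\ in $x$, and that each $\omega_{x,k}$ is centered, is supported in $\{|e|\le K\}$, and has covariance at least $I/K$. Then for almost every environment the walk is transient, $R_n/n$ converges almost surely to a positive constant, and the invariance principle holds. The limits do not depend on the environment.
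\end{corollary}

The dependence on $k$ is arbitrary. Static environments and deterministic sequences of step laws are both special cases.

Our last result needs no locality. Menshikov and Popov \cite{MP} proved a lower bound of the form $n^{1/2+\delta}$ for the range of a uniformly elliptic martingale. They left open whether its expected range can have smaller order than that of simple random walk. On $\ZZ^d$ it cannot, even if the martingale is recurrent.

\begin{theorem}\label{thm-range}
There is $C=C(d,K)$ such that every $K$-elliptic martingale satisfies, for $n\ge2$ and $\varepsilon>0$,
\[
 \PP(R_n\le\varepsilon n)\le C\varepsilon^{1/2-1/d}\quad(d\ge3),\qquad
 \PP(R_n\le\varepsilon n/\log n)\le C\varepsilon\quad(d=2).
\]
\end{theorem}

In the notation of \cite{Qin}, the walks $M(d,d_1,d_2)$ with $d_2<d$ do not satisfy \eqref{eq-ell}, and our results do not cover them. Theorem \ref{thm-lln} is false in the plane, see Remark \ref{rem-plane}.

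\subsection{Proof strategy}
The main task is to show that the walk cannot retain information about its distant past. Cut times serve this purpose in high dimensions \cite{BSZ}, but in dimension three even two-sided simple random walk has none. We use cuts that last for only one scale.

Section \ref{sec-est} shows, by the Alexandrov--Bakelman--Pucci estimate, that an elliptic martingale in dimension $d\ge3$ is rarely close to a part of its path that is much older. The walk seen from a random time therefore has stationary limits which still obey the rule $p$.

The central step is Proposition \ref{prop-unique}: all these stationary walks have the same time averages. Suppose that a stationary walk enters an unvisited ball, sets a record in direction $e_*$, and stays above this record for a time of order $r^2$. During that time it sees none of its past, so it reproduces an initial segment of the original walk. A second moment calculation, modeled on the one of Peres \cite{Peres} for points of increase, shows that this happens at scale $r$ with probability at least $c/\log r$. This bound is not summable over geometric scales. If two stationary walks had different averages, one of them would contain infinitely many long segments with the wrong average, contrary to the pointwise ergodic theorem.

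In Section \ref{sec-origin}, compactness turns this uniqueness into an averaging statement that is uniform over all sparse pasts. This proves Theorem \ref{thm-lln}. For Theorem \ref{thm-trans} we follow the scheme of \cite{Qin}: we sample the walk on a scale proportional to its distance from the target, and obtain a supermartingale until the past ceases to be sparse. Since the averaged covariance is known by then, a radial test function suffices. Section \ref{sec-app} treats cookie environments and planar martingales.

We write $B(x,r)$ for the open Euclidean ball and $S[a,b]=\{S_k:a\le k\le b\}$. The values of the positive constants $c,C$ can differ between occurrences.

\section{Occupation and half-space estimates}\label{sec-est}

Here $S$ is any $K$-elliptic martingale, and the constants do not depend on its law. Condition \eqref{eq-ell} is preserved after a finite stopping time $T$, so each estimate also holds for $(S_{T+n})_{n\ge0}$ conditionally on $\FF_T$.

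The \emph{skeleton} $W_j=S_{jK}$ has steps bounded by $K^2$ and conditional covariances at least $I/K$. Thus $|W_j-W_0|^2-j/K$ is a submartingale. Optional stopping and restarting show that the exit time $\tau_r$ of $B(S_0,r)$, for either $S$ or $W$, satisfies
\begin{equation}\label{eq-exit}
 \EE\tau_r\le Cr^2,\qquad \PP(\tau_r>n)\le2e^{-cn/r^2},\qquad r\ge1 .
\end{equation}
The maximal form of Azuma's inequality gives
\begin{equation}\label{eq-mom}
 \EE\max_{k\le n}|S_k-S_0|^j\le C_jn^{j/2}.
\end{equation}

The first lemma is a form of the discrete Alexandrov--Bakelman--Pucci estimate \cite{Lawler,KT}. We include the proof for adapted step laws.

\begin{lemma}\label{lem-abp}
For every finite $A\subset\ZZ^d$,
\[
 \EE\sum_{k<n}\ind_A(S_k)\le C\sqrt n\,|A|^{1/d}.
\]
\end{lemma}
\begin{proof}
We split the times into residue classes modulo $K$. Each class is the skeleton of a shifted walk, so it suffices to treat $W$. Let $\mathcal P$ be the compact set of centered laws on $\{e\in\ZZ^d:|e|\le K^2\}$ with covariance at least $I/K$. Fix a ball $B=B(x_0,r)$ with $r\ge1$, and put $B'=B(x_0,r+K^2)\cap\ZZ^d$. Define $g_0=0$ and
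\[
 g_{j+1}(x)=\ind_B(x)\Bigl[\ind_A(x)+\max_{\pi\in\mathcal P}\sum_e\pi(e)g_j(x+e)\Bigr].
\]
By induction, $g_j$ increases in $j$ and is at most $K((r+K^2)^2-|x-x_0|^2)$ on $B'$. Its limit $g$ is a fixed point of the recursion. Hence $g(W_j)+\sum_{i<j}\ind_A(W_i)$ is a supermartingale until $W$ leaves $B$, and the expected time in $A$ before this exit is at most $M=\max g$.

Let $y\in\RR^d$ with $|y|<M/(2r+2K^2)$. Since $g$ vanishes outside $B$, the maximum of $g(x)-y\cdot x$ over $B'$ is attained at some $x\in B$. Let $\pi_x$ be a maximizing law at $x$. The numbers $D_y(e)=g(x)+y\cdot e-g(x+e)$ are nonnegative, and their $\pi_x$-mean is $\ind_A(x)$. If $y$ and $y'$ give the same point $x$, then
\[
 \frac{|y-y'|^2}K\le\sum_e\pi_x(e)\bigl((y-y')\cdot e\bigr)^2
 \le K^2|y-y'|\sum_e\pi_x(e)|D_y(e)-D_{y'}(e)|,
\]
so $|y-y'|\le2K^3\ind_A(x)$. Comparing volumes yields $M\le Cr|A|^{1/d}$.

Now take $r=\sqrt n$ and restart at each exit, with a ball centered at the current position. The squared displacements of the resulting pieces, stopped at time $n$, have total mean at most $K^4n$. The expected number of pieces begun before time $n$ is therefore at most $1+K^4$. Summing over the pieces proves the lemma.
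\end{proof}

A path of length $m$ fills only a small part of a ball of radius $\sqrt m$ when $d\ge3$. This gives the next estimate. Put $\alpha=1/2-1/d$.

\begin{lemma}\label{lem-age}
Let $d\ge3$ and $r\ge1$, and let $T\ge r^2$ be an integer. Then
\begin{gather}
 \EE\bigl|\{x\in\ZZ^d:\operatorname{dist}(x,S[0,T])\le r\}\bigr|\le Cr^{d-2}T,\label{eq-sausage}\\
 \frac1n\sum_{t<n}\PP\bigl(\exists k\in[T,t]:|S_{t-k}-S_t|\le r\bigr)\le C(r^2/T)^\alpha .\label{eq-age}
\end{gather}
\end{lemma}
\begin{proof}
Cover $[0,T]$ by at most $2T/r^2$ intervals of length $\lceil r^2\rceil$. By \eqref{eq-mom} with $j=d$, each contributes at most $Cr^d$ to \eqref{eq-sausage}.

For \eqref{eq-age}, fix $m=2^iT\le n$ and consider $k\in[m,2m)$. If $jm\le t<(j+1)m$, then $(j-2)m<t-k<jm$. The times $t$ to be counted in this block are thus visits to the $r$-neighborhood of $S[((j-2)m)_+,jm]$, and this set is $\FF_{jm}$-measurable. By Lemma \ref{lem-abp}, \eqref{eq-sausage} and Jensen's inequality, their expected number is at most
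\[
 C\sqrt m\,(r^{d-2}m)^{1/d}=Cm(r^2/m)^\alpha .
\]
There are at most $2n/m$ blocks. Sum over the blocks and then over $i\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-range} for $d\ge3$]
We may assume $\varepsilon\le1/2$. Put $T=\lfloor1/(2\varepsilon)\rfloor$, and call $t$ old if $S_t=S_{t-k}$ for some $k\in[T,t]$. Each site is visited at no more than $T$ times that are not old. So $R_n\le\varepsilon n$ forces at least $n/2$ old times before $n$. Apply \eqref{eq-age} with $r=1$ and Markov's inequality.
\end{proof}

The remaining two lemmas let us steer the walk to a chosen place and then keep it in a half-space.

\begin{lemma}\label{lem-tube}
Fix $0<\delta<1$. Let $r$ be sufficiently large and $|z-S_0|\le r$. With probability at least $c_\delta$, the walk enters $B(z,\delta r)$ by time $C_\delta r^2$ and stays within distance $5\delta r$ of the segment $[S_0,z]$ until then.
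\end{lemma}
\begin{proof}
Let $\beta=K^5$. A skeleton step from $x$ with covariance $\Gamma$ changes $|x|^{-\beta}$ on average by
\[
 \frac\beta2|x|^{-\beta-2}\Bigl((\beta+2)\frac{x^{\mathsf T}\Gamma x}{|x|^2}-\operatorname{tr}\Gamma\Bigr)+O(|x|^{-\beta-3}).
\]
This is positive for large $|x|$, because $\Gamma\ge I/K$ and $\operatorname{tr}\Gamma\le K^4$. Put $s=\delta r$. By optional stopping, a skeleton started in $B(y,2s)$ enters $B(y,s)$ before leaving $B(y,4s)$ with probability at least $2^{-\beta}(2^{-\beta}-4^{-\beta})$. By \eqref{eq-exit}, it does so within $Cs^2$ steps with at least half this probability. Apply this successively to $\lceil1/\delta\rceil$ equally spaced points $y$ of the segment, ending at $z$.
\end{proof}

Write $\ell(x)=e_*\cdot x$. The process $\ell(S_k)$ has integer steps bounded by $K^2$.

\begin{lemma}\label{lem-half}
Let $\sigma=\inf\{k:\ell(S_k)<\ell(S_0)\}$. For $h,n\ge1$,
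\begin{equation}\label{eq-ruin}
 \PP\bigl(\exists k<\sigma:\ell(S_k-S_0)\ge h\bigr)\le C/h,\qquad \PP(\sigma>n)\le C/\sqrt n .
\end{equation}
There is a constant $b\ge1$ such that, for large $n$,
\begin{equation}\label{eq-meander}
 \PP\Bigl(\sigma>n,\ \max_{k\le n}|S_k-S_0|\le b\sqrt n\Bigr)\ge c/\sqrt n .
\end{equation}
\end{lemma}
\begin{proof}
Put $L_k=\ell(S_k-S_0)$. The first bound follows from the nonnegative martingale $L_{k\wedge\sigma}+K^2$. Let $\tau$ be the exit time of $L$ from $[0,h)$, rounded up to a multiple of $K$. Optional stopping for $L_{jK}^2-j/K$ and the first bound give $\EE\tau\le K^2\EE L_\tau^2\le Ch$. Hence $\PP(\sigma>n)\le C/h+Ch/n$, and $h=\sqrt n$ gives the second bound.

It follows that $\EE(\sigma\wedge n)\le C\sqrt n$. By Doob's inequality,
\begin{equation}\label{eq-doob}
 \EE\max_{k\le\sigma\wedge n}|S_k-S_0|^2\le C\sqrt n .
\end{equation}
Since $L_\sigma\le-1$, we have $\EE[L_n;\sigma>n]\ge\PP(\sigma\le n)\ge1/2$ for large $n$. The Cauchy--Schwarz inequality and \eqref{eq-doob} give $\PP(\sigma>n)\ge c/\sqrt n$. By \eqref{eq-doob} again, the restriction on the maximum removes probability at most $C/(b^2\sqrt n)$. Choose $b$ large.
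\end{proof}

\section{The stationary walk}\label{sec-stat}

In this section and the next, $d\ge3$ and $\PP$ is the law of a fixed local balanced walk. For a two-sided sequence $(\xi_k)_{k\in\ZZ}$, define $S$ by $S_0=0$ and $S_{k+1}-S_k=\xi_k$. Let $\FF_n=\sigma(\xi_k:k<n)$, and define $\Lambda_n$ using all integers $k<n$. A \emph{stationary version} of the walk is a shift-invariant law $\mu$ on such sequences under which $\Lambda_0$ is almost surely finite, \eqref{eq-ell} and \eqref{eq-rule} hold, and \eqref{eq-straight} holds if $\rho>0$. We abbreviate $f(\Lambda_k,\xi_k)$ to $f_k$.

\begin{proposition}\label{prop-unique}
For every bounded $f$ there is a constant $q(f)$ such that, under every stationary version, $n^{-1}\sum_{k=0}^{n-1}f_k\to q(f)$ almost surely.
\end{proposition}

\subsection{Inserting an initial segment}
We first find room for the segment. Put $u=e_*/|e_*|$. Given $\varepsilon_0>0$, let $G_r\in\FF_0$ be the event that some lattice point $z\in B(ru/2,r/4)$ is at distance more than $\varepsilon_0r$ from $\{S_k:k\le0\}$.

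\begin{lemma}\label{lem-room}
There is $\varepsilon_0\in(0,1/4)$ such that $\mu(G_r)\ge1/2$ for all large $r$ and every stationary version $\mu$.
\end{lemma}
\begin{proof}
Stationarity and \eqref{eq-age}, with $n\to\infty$, give
\[
 \mu(\exists k\ge T:|S_{-k}|\le r)\le C(r^2/T)^\alpha .
\]
Take $T=\lceil Mr^2\rceil$, with $M$ a constant so large that this bound is at most $1/4$. By \eqref{eq-sausage}, the expected number of lattice points within $\varepsilon_0r$ of $S[-T,0]$ is at most $CM\varepsilon_0^{d-2}r^d$. For small $\varepsilon_0$, these include all lattice points of $B(ru/2,r/4)$ with probability at most $1/4$. If neither exceptional event occurs, then $G_r$ does.
\end{proof}

A word $w=(w_0,\ldots,w_{n-1})$ of steps defines a path $s_0=0,s_1,\ldots,s_n$ with no earlier history. Let $\Lambda_j(w)$ be its view at time $j$, and let $\PP(w)$ be the probability that the original walk begins with $w$. Let $\cA_n$ be the set of words such that
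\[
 w_j=e_*\quad(j<\rho),\qquad \ell(s_j)\ge\ell(s_\rho)\quad(\rho\le j\le n),\qquad \max_{j\le n}|s_j|\le2b\sqrt n .
\]
By \eqref{eq-straight} and \eqref{eq-meander} applied at time $\rho$, for large $n$ we have
\begin{equation}\label{eq-An}
 \PP(\cA_n)\ge c/\sqrt n .
\end{equation}
We say that $w$ is \emph{inserted at time $t$} if $(\xi_t,\ldots,\xi_{t+n-1})=w$ and $\Lambda_{t+j}=\Lambda_j(w)$ for $\rho\le j<n$. Set $n_r=\lfloor(\varepsilon_0r/(8b))^2\rfloor$.

\begin{lemma}\label{lem-insert}
There are $c,C_1>0$ with the following property. Let $r$ be large, let $n=n_r$, and let $\cW\subseteq\cA_n$ satisfy $\PP(\cW)\ge\PP(\cA_n)/2$. Then for every stationary version $\mu$,
\[
 \mu\bigl(\text{a word of $\cW$ is inserted at some }t\in[0,C_1r^2]\bigm|\FF_0\bigr)\ge\frac c{\log r}\,\ind_{G_r}.
\]
\end{lemma}
\begin{proof}
We work conditionally on $\FF_0$ and on the event $G_r$, with a fixed choice of its point $z$. Note that $u\cdot z\ge r/4$ and $|z|\le3r/4$. For $i\ge1$ let
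\[
 t_i=\inf\{t\ge0:\ell(S_t)\ge iK^2\}.
\]
If $t_i$ is finite, then $\ell(S_k)<\ell(S_{t_i})<(i+1)K^2$ for $0\le k<t_i$. Put $\delta=\varepsilon_0/200$ and let $C_1$ be the constant $C_\delta$ of Lemma \ref{lem-tube}. Call $i$ \emph{good} if $t_i\le C_1r^2$ and $|S_{t_i}-z|\le\varepsilon_0r/4$. This event belongs to $\FF_{t_i}$, and it forces $i\le r$.

We claim that the expected number of good indices is at least $cr$. Suppose that the event of Lemma \ref{lem-tube} occurs, and take one of the at least $cr$ indices with
\[
 u\cdot z-2\delta r\le iK^2/|e_*|\le u\cdot z-\delta r .
\]
Then $t_i$ comes no later than the entrance to $B(z,\delta r)$, and $|u\cdot(S_{t_i}-z)|\le2\delta r$. Also $S_{t_i}$ is within $5\delta r$ of $\lambda z$ for some $\lambda\in[0,1]$. Hence $(1-\lambda)u\cdot z\le7\delta r$, so $1-\lambda\le28\delta$ and $|S_{t_i}-z|\le26\delta r$. Thus $i$ is good, and the claim follows.

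Suppose next that $i$ is good and that the walk follows the first $j$ steps of a word $w\in\cA_n$ after $t_i$, where $\rho\le j<n$. Then $|S_{t_i+j}-z|\le\varepsilon_0r/2$, so $S_{t_i+j}$ is farther than $\rho$ from every $S_k$ with $k\le0$. For $0\le k<t_i$ we have $\ell(S_{t_i+j}-S_k)>\rho|e_*|^2$, which again gives $|S_{t_i+j}-S_k|>\rho$. Therefore $\Lambda_{t_i+j}=\Lambda_j(w)$. By \eqref{eq-rule} and \eqref{eq-straight}, when $i$ is good,
\begin{equation}\label{eq-dominate}
 \mu(w\text{ is inserted at }t_i\mid\FF_{t_i})\ge K^{-\rho}\prod_{j=\rho}^{n-1}p(\Lambda_j(w),w_j)\ge K^{-\rho}\,\PP(w).
\end{equation}

Let $E_i$ be the event that $i$ is good and a word of $\cW$ is inserted at $t_i$, and put $N=\sum_{i\le r}\ind_{E_i}$. By the claim, \eqref{eq-An} and \eqref{eq-dominate}, the mean of $N$ is at least $c$.

On $E_j$, the process $\ell(S)$ does not fall below $\ell(S_{t_j})$ for $n$ steps. So \eqref{eq-ruin} gives $\mu(E_j\mid\FF_{t_j})\le C/r$. If $i<j$, then on $E_i\cap E_j$ it also does not fall below $\ell(S_{t_i})$ between $t_i$ and $t_j\wedge(t_i+n)$. This last event is determined at time $t_j$. By \eqref{eq-ruin}, its probability is at most $C/(j-i)+C/r$. The second moment of $N$ is therefore at most
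\[
 C+\sum_{i<j\le r}\frac C{(j-i)r}\le C\log r .
\]
The Cauchy--Schwarz inequality now shows that $N\ge1$ with probability at least $c/\log r$.
\end{proof}

\subsection{Uniqueness of the time averages}
The words in Lemma \ref{lem-insert} are chosen using only $\PP$. We can thus insert the same words into different stationary versions.

\begin{proof}[Proof of Proposition \ref{prop-unique}]
Under a stationary version, the averages of $f_k$ converge almost surely to a shift-invariant variable $F$, by Birkhoff's theorem. The backward averages have the same limit, so $F$ is $\FF_0$-measurable up to a null set. Conditioning on an event of positive probability defined by $F$ therefore gives another stationary version. If the proposition fails, we obtain a number $a$ and stationary versions $\mu_-$ and $\mu_+$ with
\[
 \mu_-(F<a)=\mu_+(F>a)=1 .
\]

For $w\in\cA_n$, let $\bar f(w)$ be the average of $f(\Lambda_j(w),w_j)$ over $\rho\le j<n$. Fix an integer $L$ with $L^2\ge C_1+2$, and put $r_k=L^k$ and $T_k=r_k^2$. For each $k$, one of the sets $\{\bar f\ge a\}$ and $\{\bar f\le a\}$ carries at least half of the $\PP$-mass of $\cA_{n_{r_k}}$. The same alternative holds on a set $\mathcal I$ of large integers with $\sum_{k\in\mathcal I}1/k=\infty$. By symmetry we may assume that it is the first, and we work under $\mu_-$.

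Let $G'_k\in\FF_{T_k}$ be the event $G_{r_k}$ shifted to time $T_k$. Let $H_k\in\FF_{T_{k+1}}$ be the event that $[T_k,T_{k+1})$ contains $n_{r_k}-\rho$ consecutive times over which the average of $f_j$ is at least $a$. Lemma \ref{lem-insert} gives
\[
 \mu_-(H_k\mid\FF_{T_k})\ge\frac ck\,\ind_{G'_k},\qquad k\in\mathcal I .
\]
The averages of $\ind_{G'_k}$ over $k\in\mathcal I\cap[1,m]$, with weights proportional to $1/k$, lie in $[0,1]$. By Lemma \ref{lem-room} their means are at least $1/2$. By Fatou's lemma, their upper limit as $m\to\infty$ is positive with positive probability. On this event $\sum_{k\in\mathcal I}\mu_-(H_k\mid\FF_{T_k})=\infty$, so infinitely many $H_k$ occur, by L\'evy's conditional Borel--Cantelli lemma.

On the other hand, $\sum_{j=0}^{m-1}f_j=mF+o(m)$ and $n_{r_k}\ge cT_{k+1}$. The averages in the definition of $H_k$ thus converge uniformly to $F<a$. Almost surely only finitely many $H_k$ occur, which is a contradiction.
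\end{proof}

\section{The walk started from the origin}\label{sec-origin}

\subsection{Averages after a sparse past}
We return to the law $\PP$. Call a time $t$ \emph{$(m,\delta)$-sparse} if
\[
 \bigl|S[0,t]\cap B(S_t,\sqrt m/\delta)\bigr|\le\delta m^{d/2}.
\]
This restricts only the volume of the past, and not its shape.

\begin{proposition}\label{prop-forget}
For every bounded $f$ and $\eta>0$ there is $\delta>0$ such that, for all $t\ge0$ and $m\ge1/\delta$,
\begin{equation}\label{eq-forget}
 \EE\biggl[\Bigl|\frac1m\sum_{k=t}^{t+m-1}f_k-q(f)\Bigr|\biggm|\FF_t\biggr]\le\eta
 \qquad\text{if $t$ is $(m,\delta)$-sparse}.
\end{equation}
\end{proposition}
\begin{proof}
Suppose not. Then there are $\delta_j\to0$, $m_j\to\infty$, and histories up to times $t_j$ that have positive probability, are $(m_j,\delta_j)$-sparse, and violate \eqref{eq-forget}. Under $\PP_j$, condition the walk on the $j$-th history and let $U$ be an independent uniform time in $[t_j,t_j+m_j)$. We first show that, for $T\ge(\rho+1)^2$,
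\begin{equation}\label{eq-tight}
 \limsup_{j\to\infty}\PP_j\bigl(\exists k\in[T,U]:|S_{U-k}-S_U|\le\rho\bigr)\le CT^{-\alpha}.
\end{equation}
The indices with $U-k\ge t_j$ are covered by \eqref{eq-age}. For the others, note from \eqref{eq-mom} that $S_U\in B(S_{t_j},\sqrt{m_j}/\delta_j-\rho)$ except with probability $C\delta_j^2$. This ball contains at most $C\delta_jm_j^{d/2}$ sites within distance $\rho$ of $S[0,t_j]$. By Lemma \ref{lem-abp}, the probability that $S_U$ is one of them is at most $C\delta_j^{1/d}$. This proves \eqref{eq-tight}.

Set $\xi_k=0$ for $k<0$, without changing the views. The steps take finitely many values, so along a subsequence the laws of $(\xi_{U+k})_{k\in\ZZ}$ converge weakly to a law $\mu$. It is shift-invariant because $m_j\to\infty$. By \eqref{eq-tight},
\[
 \mu(\exists k\ge T:|S_{-k}|\le\rho)\le CT^{-\alpha},
\]
so $\Lambda_0$ is finite $\mu$-almost surely.

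Let $\Phi$ be a bounded function of $\xi_{-N},\ldots,\xi_N$ and $\Lambda_0,\ldots,\Lambda_N$, and let $\Phi^U$ be the same function with all indices shifted by $U$. Delete from each view the entries of age at least $T$. This turns $\Phi$ into a function of finitely many steps. By the last two displays, it changes the expectation by at most $C_\Phi T^{-\alpha}+o(1)$, under both $\PP_j$ and $\mu$. Letting $j\to\infty$ and then $T\to\infty$ gives
\begin{equation}\label{eq-pass}
 \EE_j\Phi^U\longrightarrow\int\Phi\,d\mu .
\end{equation}

Take $\Phi=g\,(\ind_{\{\xi_0=e\}}-p(\Lambda_0,e))$, where $g\ge0$ depends on finitely many past steps. Then $\EE_j\Phi^U=0$, so $\mu$ satisfies \eqref{eq-rule}. Conditions \eqref{eq-ell} and \eqref{eq-straight} pass to the limit in the same way. Thus $\mu$ is a stationary version.

Finally take $\Phi_N=|N^{-1}\sum_{k=0}^{N-1}f_k-q(f)|$. By the triangle inequality, the expectation in \eqref{eq-forget} for the $j$-th history is at most $\EE_j\Phi_N^U+CN/m_j$. Hence \eqref{eq-pass} gives $\int\Phi_N\,d\mu\ge\eta$ for every $N$. This contradicts Proposition \ref{prop-unique}.
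\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lln}]
Fix $\eta>0$ and take $\delta$ from Proposition \ref{prop-forget}. Put $m=\lceil n^{3/4}\rceil$. Since $m^{d/2}\ge n^{9/8}$, every $t\le n$ is $(m,\delta)$-sparse when $n$ is large. Divide $[0,n)$ into $\lfloor n/m\rfloor$ blocks of length $m$ and a remainder of length $o(n)$. The average of $f_k$ over each block has conditional mean within $\eta$ of $q(f)$. Azuma's inequality for the centered block averages gives
\[
 \PP\Bigl(\Bigl|\frac1n\sum_{k<n}f_k-q(f)\Bigr|>3\eta\Bigr)\le2\exp(-c_\eta n^{1/4})
\]
for large $n$. The Borel--Cantelli lemma yields \eqref{eq-lln}.

The indicator of a first visit is a function of the view. So $R_n/n$ converges to a constant, and this constant is positive by Theorem \ref{thm-range}. The conditional covariance $\Gamma_k=\sum_ep(\Lambda_k,e)ee^{\mathsf T}$ is also a function of the view. Its averages converge almost surely to a constant matrix $\Sigma$, and \eqref{eq-ell} gives $\Sigma\ge I/K^2$. A martingale with bounded steps whose averaged conditional covariances converge to $\Sigma$ scales to Brownian motion with covariance $\Sigma$ \cite[Theorem 7.1.4]{EK}.
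\end{proof}

\subsection{Returns and the proof of Theorem \ref{thm-trans}}
Fix $v\in\ZZ^d$ and $0<a<d-2$, and put $Y_n=\Sigma^{-1/2}(S_n-v)$. The constants below may depend on $a$ and on the walk, but not on $v$. For a parameter $r_0$, let
\[
 \zeta=\inf\bigl\{t:\ |\{k\le t:|Y_k|\le s\}|>s^{5/2}\text{ for some }s=2^jr_0,\ j\ge0\bigr\}.
\]
The exponent $5/2$ lies between $2$ and $d$. It is small enough to make the past sparse before $\zeta$, and large enough to make $\{\zeta<\infty\}$ unlikely.

\begin{lemma}\label{lem-return}
Let $r_0$ be sufficiently large. For every finite stopping time $T$ and $r\ge r_0$,
\begin{equation}\label{eq-return}
 \PP\bigl(\exists n\in[T,\zeta):|Y_n|\le r\bigm|\FF_T\bigr)\le(2r/|Y_T|)^a .
\end{equation}
Moreover, $\PP(\zeta<\infty)\le C\exp(-c\sqrt{r_0})$.
\end{lemma}
\begin{proof}
Let $V(y)=|y|^{-a}$, whose Laplacian is $-a(d-2-a)|y|^{-a-2}$. Let $\eta>0$ be small, and take $\delta$ from Proposition \ref{prop-forget} for the entries of $\Gamma_k$. Consider a stopping time $t$ with $t<\zeta$ and $R=|Y_t|\ge r_0$. Put
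\[
 m=\lceil\eta^2R^2\rceil,\qquad t'=(t+m)\wedge\inf\{n\ge t:|Y_n-Y_t|\ge R/4\},\qquad D=Y_{t'}-Y_t .
\]
Since $t<\zeta$, the ball $B(S_t,\sqrt m/\delta)$ contains at most $C_\delta R^{5/2}$ visited sites. For large $r_0$ it follows that $t$ is $(m,\delta)$-sparse. We may also assume that $m\ge1/\delta$ and $|D|\le R/2$.

By \eqref{eq-mom}, the conditional probability of $t'<t+m$ is at most $C\eta^2$. Hence \eqref{eq-forget} and \eqref{eq-mom} give
\[
 \EE[D\mid\FF_t]=0,\qquad \bigl\|\EE[DD^{\mathsf T}\mid\FF_t]-mI\bigr\|\le C\eta m,\qquad \EE[|D|^3\mid\FF_t]\le C\eta mR .
\]
Taylor's formula yields
\begin{equation}\label{eq-drift}
 \EE[V(Y_{t'})\mid\FF_t]-V(Y_t)\le mR^{-a-2}\Bigl(-\frac{a(d-2-a)}2+C\eta\Bigr)\le0,
\end{equation}
once $\eta$ is small enough. The constants are chosen in the order $\eta,\delta,r_0$.

For \eqref{eq-return} we may assume $|Y_T|>2r$. Set $T_0=T$ and $T_{j+1}=T_j'$, and stop at the first index $J$ with $T_J\ge\zeta$ or $|Y_{T_J}|\le2r$. By \eqref{eq-drift}, $V(Y_{T_{j\wedge J}})$ is a nonnegative supermartingale. For $j<J$ we have $|Y_n|>r$ throughout $[T_j,T_{j+1}]$. The event in \eqref{eq-return} therefore implies $T_J<\zeta$ and $|Y_{T_J}|\le2r$. The maximal inequality proves \eqref{eq-return}.

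Now fix $s\ge r_0$ and let $N_s=|\{k<\zeta:|Y_k|\le s\}|$. From $\{|Y|\le s\}$, the walk reaches $\{|Y|\ge2^{1+1/a}s\}$ in expected time at most $Cs^2$, by \eqref{eq-exit}. By \eqref{eq-return}, it then comes back before $\zeta$ with probability at most $1/2$. So after any stopping time, the remaining contribution to $N_s$ has conditional mean at most $Cs^2$. Markov's inequality and restarting give $\PP(N_s\ge x)\le2e^{-cx/s^2}$. If $\zeta<\infty$, then $N_s\ge s^{5/2}-1$ for some $s=2^jr_0$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-trans}]
Let $N$ be the total number of visits to $v$. On $\{\zeta=\infty\}$ we have $N\le r_0^{5/2}$. Since $r_0$ can be any large number, Lemma \ref{lem-return} gives $\PP(N>x)\le C\exp(-cx^{1/5})$. The walk is thus transient, and all moments of $N$ are bounded uniformly in $v$.

For large $n$, take $r_0=(\log n)^3$ and let $T$ be the first time that $|Y|\ge\sqrt n/\log n$. By \eqref{eq-exit}, $\PP(T>n)\le2\exp(-c(\log n)^2)$. Lemma \ref{lem-return} now gives, for $r\ge r_0$,
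\begin{equation}\label{eq-late}
 \PP(\exists k\ge n:|Y_k|\le r)\le C\Bigl(\frac{r\log n}{\sqrt n}\Bigr)^a+C\exp\bigl(-c(\log n)^{3/2}\bigr).
\end{equation}
By H\"older's inequality, for every $j>1$,
\[
 \sum_{k\ge n}\PP(S_k=v)\le(\EE N^j)^{1/j}\,\PP(\exists k\ge n:S_k=v)^{1-1/j}.
\]
Use \eqref{eq-late} with $r=r_0$, and choose $a$ close to $d-2$ and $j$ large. This proves \eqref{eq-tail} for large $n$, and the bound on $\EE N$ covers small $n$.

Finally, take $v=0$ and $r=n^{1/2-\varepsilon}$ in \eqref{eq-late}. The bound is summable over dyadic $n$, so the lower limit of $\log(1+|S_n|)/\log n$ is at least $1/2$ almost surely. Azuma's inequality and the Borel--Cantelli lemma give the matching upper limit.
\end{proof}

\section{Cookie environments and planar martingales}\label{sec-app}

Averaging over an i.i.d.\ cookie environment produces a local rule, so the corollary follows quickly.

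\begin{proof}[Proof of Corollary \ref{cor-cookie}]
Under the averaged law, the probability of a finite path is $\prod_x\EE\prod_k\omega_{x,k}(e_{x,k})$, where $e_{x,1},e_{x,2},\ldots$ are its successive steps from $x$. The conditional law of the next step thus depends only on the earlier steps from the current site. It is a mixture of centered laws with covariance at least $I/K$. The averaged walk is therefore a local balanced walk with $\rho=0$.

By Fubini's theorem, the almost sure conclusions of Theorems \ref{thm-trans} and \ref{thm-lln} hold in almost every environment. In particular, $n^{-1}\sum_{k<n}\xi_k\xi_k^{\mathsf T}$ converges to a deterministic matrix. In a fixed environment $S$ is again a martingale with bounded steps, and this sum differs from the sum of its conditional covariances by $o(n)$ almost surely. The invariance principle follows from \cite[Theorem 7.1.4]{EK}.
\end{proof}

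Lemma \ref{lem-age} has no gain in the plane. There we use a Fourier argument, patterned on the $L^2$ estimate for nondivergence equations under the Cordes condition \cite{Talenti}.

\begin{proof}[Proof of Theorem \ref{thm-range} for $d=2$]
Let $L(x)=\sum_{j<n}\ind_{\{W_j=x\}}$. We prove that
\begin{equation}\label{eq-silt}
 \EE\sum_xL(x)^2\le Cn\log n,\qquad n\ge2 .
\end{equation}
The skeleton visits at least $n^2/\sum_xL(x)^2$ sites in $n$ steps, so the theorem then follows from Markov's inequality.

Let $\pi_j$ be the conditional law of $W_{j+1}-W_j$, and put $L_e(x)=\sum_{j<n}\ind_{\{W_j=x\}}\pi_j(e)$. Define $h,g_1,g_2$ by
\[
 \sum_eL_e(x)\,ee^{\mathsf T}=\begin{pmatrix}h(x)+g_1(x)&g_2(x)\\ g_2(x)&h(x)-g_1(x)\end{pmatrix}.
\]
The smaller eigenvalue is at least $L(x)/K$, and $h\le K^4L$. Hence
\begin{equation}\label{eq-cordes}
 (g_1^2+g_2^2)^{1/2}\le(1-K^{-5})h,\qquad 0\le L_e\le L\le Kh .
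\end{equation}
Write $\hat h(\theta)=\sum_xh(x)e^{i\theta\cdot x}$ for $\theta=|\theta|(\cos\phi,\sin\phi)\in[-\pi,\pi]^2$. Taylor expansion of the compensator of $e^{i\theta\cdot W_j}$ gives
\[
 e^{i\theta\cdot W_n}-e^{i\theta\cdot W_0}=M(\theta)-\frac{|\theta|^2}2\bigl(\hat h+\hat g_1\cos2\phi+\hat g_2\sin2\phi\bigr)+\sum_eO(|\theta|^3)\,\hat L_e,
\]
where the martingale term satisfies $\EE|M(\theta)|^2\le Cn|\theta|^2$. Since also $|\hat h|\le K^4n$,
\begin{equation}\label{eq-fourier}
 |\hat h|\le\bigl(|\hat g_1|^2+|\hat g_2|^2\bigr)^{1/2}+C|\theta|\sum_e|\hat L_e|+Q,\qquad
 Q=\min\Bigl(K^4n,\frac{2|M|+4}{|\theta|^2}\Bigr).
\end{equation}
We have $\EE Q^2\le C\min(n^2,n/|\theta|^2)$, and thus $\EE\|Q\|_2^2\le Cn\log n$.

Let $\psi$ be the Fej\'er kernel on $\ZZ^2$ with $\hat\psi(\theta)=(1-|\theta_1|/\eta)_+(1-|\theta_2|/\eta)_+$. It is nonnegative and $\psi(0)>0$. The inequalities \eqref{eq-cordes} remain true when each function is convolved with $\psi$. Multiply \eqref{eq-fourier} by $\hat\psi$ and apply Plancherel's identity to obtain
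\[
 \|\psi*h\|_2\le(1-K^{-5}+C\eta)\|\psi*h\|_2+C\|Q\|_2 .
\]
For a small fixed $\eta$, this gives $\EE\|\psi*h\|_2^2\le Cn\log n$. Since $\psi*h\ge\psi(0)L/K$, we get \eqref{eq-silt}.
\end{proof}

\begin{remark}\label{rem-plane}
In the plane, \eqref{eq-lln} and the invariance principle can fail even when the step law depends only on the number of earlier visits to the current site. Fix $J$. The expected fraction of times $t<n$ at which $S_t$ has fewer than $J$ earlier visits tends to zero, uniformly over planar $K$-elliptic martingales. Otherwise, averaging over time as in Proposition \ref{prop-forget} would give a stationary planar martingale whose past visits $S_0$ finitely often with positive probability. This is impossible, because a stationary ergodic planar walk that satisfies the central limit theorem is recurrent \cite{Conze,Schmidt}.

We can therefore choose $J_1<J_2<\cdots$ so that, for any rule, the expected fraction of departures before time $J_{i+1}$ whose number of earlier visits lies in $[J_i,J_{i+1})$ tends to one. Use two elliptic laws with different covariances on alternate intervals. Then $\operatorname{Cov}(S_n)/n$ does not converge.
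\end{remark}

\end{document}
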